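\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}\def\PP{{\mathbb P}}\def\HH{{\mathbb H}^n_{\mathbb C}}
\def\G{\Gamma}\def\bG{{\mathbf G}}\def\g{{\mathfrak g}}
\def\SU{{\rm SU}}\def\SL{{\rm SL}}\def\GL{{\rm GL}}
\def\Hom{{\rm Hom}}\def\Sym{{\rm Sym}}\def\tr{{\rm tr}\,}
\def\cL{{\mathcal L}}\def\cC{{\mathcal C}}\def\cV{{\mathcal V}}\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}\def\cF{{\mathcal F}}\def\cX{{\mathcal X}}\def\cN{{\mathcal N}}
\def\cM{{\mathcal M}}\def\cE{{\mathcal E}}\def\cI{{\mathcal I}}
\def\la{\langle}\def\ra{\rangle}\def\ov{\overline}

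\begin{document}

\title[Superrigidity in bounded dimension]{Superrigidity in bounded dimension for uniform complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 5$ and $r\geq 1$. We prove that there are uniform lattices $\G\subset\SU(n,1)$, in infinitely many commensurability classes, such that every representation $\G\to\GL(r,\C)$ extends to $\SU(n,1)$ up to a representation in a compact group. No maximality, discreteness or density assumption is made on the representation. The lattices are explicit congruence groups, attached to Hermitian forms over CM fields which ramify at a prime $p\geq 2r+3$. When $n$ is odd, we also prove that their normal subgroups of index prime to $p$ are congruence subgroups. The proofs use the reduction modulo $p$ of the ball quotient, which for odd $n$ is smooth and carries a contact structure.
\end{abstract}

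\maketitle
\tableofcontents

\section{Introduction}

By Margulis' superrigidity theorem \cite{Ma}, a lattice in a simple Lie group of real rank at least 2 has essentially no linear representations other than those of the ambient group. The same holds in ${\rm Sp}(n,1)$ and ${\rm F}_4^{-20}$ by \cite{C2,GS}. The situation is far less clear for complex hyperbolic lattices, that is, lattices in $\SU(n,1)$ with $n\geq 2$. Some of the Deligne--Mostow lattices in $\SU(2,1)$ and $\SU(3,1)$ have Zariski dense representations which do not extend. Whether other lattices of $\SU(n,1)$ could be superrigid is an open question, see the survey \cite{Fi}.

\medskip

Most known rigidity theorems put a condition on the representation. It may be assumed close to one which extends \cite{GM,Kl1}, or compatible with many totally geodesic subspaces \cite{BFMS,BMSU}. It may also be assumed \emph{maximal}, meaning that the target is of Hermitian type and the Toledo invariant reaches the Milnor--Wood bound. Following \cite{C1,BI,Po}, V.~Koziarz and J.~Maubon \cite{KM} proved that a maximal representation of a uniform lattice in a classical group is the product of a representation of $\SU(n,1)$ and a representation in a compact group. They also asked how large the Toledo invariant can be when maximal representations do not exist.

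Much less is known about arbitrary representations. A.~Reznikov \cite{Re} treated the representations in $\SL(3,\C)$ of certain lattices of $\SU(2,1)$. B.~Klingler \cite{Kl2} proved that, for $n+1$ prime, the representations of dimension at most $n-1$ of Kottwitz lattices are rigid. Neither result goes beyond the dimension $n+1$ of the standard representation.

\medskip

We show here that, for a suitable choice of the lattice, the conclusion of Margulis' theorem holds for all representations up to any prescribed dimension.

Let $m=n+1$, let $p\geq 5$ be a prime, and consider the following data.
\begin{itemize}
\item A totally real field $F\neq\Q$ in which $p$ splits completely.
\item A totally imaginary quadratic extension $E/F$, which is ramified at one place $v$ above $p$ and split at the other places above $p$. We fix a uniformizer $\pi$ of $E_v$ with $\bar\pi=-\pi$.
\item A Hermitian space $(V,h)$ of dimension $m$ over $E$, of signature $(n,1)$ at one real place of $F$ and positive definite at the others.
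\item An $O_E$-lattice $\Lambda\subset V$, self-dual at the places $w\neq v$ above $p$. We require $\Lambda_v$ to be the orthogonal sum of $\lfloor m/2\rfloor$ planes with Gram matrix $\left(\begin{smallmatrix}0&\pi\\-\pi&0\end{smallmatrix}\right)$ and, if $m$ is odd, of a line spanned by a vector of unit norm.
\end{itemize}
Put $\bG={\rm Res}_{F/\Q}\SU(V)$, so that $\bG(\R)$ is the product of $\SU(n,1)$ and a compact group. Put $\G(N)=\{\gamma\in\bG(\Q)\mid(\gamma-1)\Lambda\subset N\Lambda\}$. We call a subgroup $\G\subset\bG(\Q)$ a \emph{$p$-special lattice} if it contains $\G(N)$ with finite index for some $N$ prime to $p$. It is then a uniform lattice in $\SU(n,1)$.

Such lattices exist for all $n$ and $p$. Take for $F$ a real quadratic field in which $p$ splits, $E=F(\sqrt{-a})$ and $h={\rm diag}(1,\dots,1,b)$. The requirements amount to finitely many local conditions on $a$ and $b$, which can be met by weak approximation. Varying $E$ gives infinitely many commensurability classes.

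\begin{theo}\label{main}
Let $\G$ be a $p$-special lattice in $\SU(n,1)$, $n\geq 5$. Let $\rho:\G\to\GL(r,\C)$ be any representation with $2r+3\leq p$. Then there are an algebraic representation $\tilde\rho:\bG_\C\to\GL_r$ and a representation $\chi$ of $\G$ with finite image, commuting with $\tilde\rho$, such that $\rho(\gamma)=\tilde\rho(\gamma)\chi(\gamma)$ for all $\gamma\in\G$.
\end{theo}

Thus every linear target group admits complex hyperbolic lattices which are superrigid with respect to it:

\begin{coro}\label{geom}
Let $G\subset\GL(r,\C)$ be a real algebraic group, or the identity component of one. Let $\G\subset\SU(n,1)$ be $p$-special with $n\geq5$ and $p\geq 2r+3$, and let $\rho:\G\to G$ be any representation.
\begin{enumerate}
\item We have $\rho=\rho_0\times\rho_{\rm cpt}$, where $\rho_0:\SU(n,1)\to G$ is a continuous homomorphism and $\rho_{\rm cpt}$ takes values in a compact subgroup centralizing $\rho_0$.
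\item If $G$ is semisimple, every $\rho$-equivariant harmonic map from $\HH$ to the symmetric space of $G$ is totally geodesic. This applies in particular to holomorphic maps.
\item If $G$ is of Hermitian type, $\rho$ and $\rho_0$ have the same Toledo invariant. If $G=\SU(n',1)$, then $\rho$ is either maximal or has relatively compact image.
\end{enumerate}
\end{coro}

For these lattices and targets, (3) reduces the question of \cite{KM} to the representation theory of $\SU(n,1)$. It also proves in this range the conjecture that convex cocompact representations in $\SU(n',1)$ preserve a totally geodesic copy of $\HH$, see \cite[Conjecture 1.4]{Hu}.

The proof also gives a form of the congruence subgroup property in real rank one.

\begin{theo}\label{csp}
Let $\G$ be a $p$-special lattice in $\SU(n,1)$, with $n\geq5$ odd. Every normal subgroup of $\G$ of finite index prime to $p$ contains $\G(N)$ for some $N$ prime to $p$.
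\end{theo}

Some bound on $r$ is needed in Theorem~\ref{main}. Indeed $\G$ has congruence subgroups with positive first Betti number \cite{Ka}, and one can induce a character of infinite order from such a subgroup. These representations have virtually abelian image. We do not settle whether a $p$-special lattice is superrigid for Zariski dense representations in \emph{all} simple groups at once.

\medskip

To prove the theorems for $n$ odd, we reduce $X=\G\backslash\HH$ modulo $p$. Although $p$ is ramified, $X$ has a smooth reduction $Y$ by results of Pappas--Rapoport and Rapoport--Smithling--Zhang. In \S\ref{model} we show that $Y$ is a contact manifold. In \S\ref{strata} we construct a chain of Hasse invariants which cuts $Y$ down to a configuration of rational curves. This has two consequences.

The first is that the basic locus carries the whole fundamental group of $Y$. That locus is uniformized by a lattice in a $p$-adic group of \emph{higher} rank, and we deduce that $\pi_1(Y)$ is a congruence completion (\S\ref{fund}).

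The second is that symmetric differentials of degree at most $(p-3)/2$ on $Y$ vanish on the contact distribution. A contact form is never proportional to a nonzero closed form, so $Y$ has no closed multivalued 1-form of small degree. In \S\ref{reps} we deduce that every flat bundle of small rank on $X$ has good reduction, and that its monodromy factors through $\pi_1(Y)$. The case of even $n$ follows by restricting to totally geodesic divisors (\S\ref{even}).

\medskip

Several ideas come from earlier work. Y.~Ihara \cite{Ih} used supersingular points to study the fundamental groups of modular curves over finite fields. Our strata are modelled on those of K3 moduli spaces \cite{Og,EvdG}. Hasse invariants were used to prove connectedness by F.~Oort \cite{Oo}, and to prove vanishing of automorphic forms in \cite{GK}. The link between symmetric differentials and rigidity is due to D.~Arapura \cite{Ar}, and is the basis of \cite{Kl2}. Letting Frobenius permute a finite set of flat bundles, and then counting $\ell$-adic companions, is the method of H.~Esnault and M.~Groechenig \cite{EG2}. They treat rigid bundles at a large prime chosen after the bundles. Here the prime is imposed by the lattice, and both rigidity and good reduction have to be proved.

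\section{The ball quotient modulo $p$}\label{model}

We first make a reduction valid for all $n$. Suppose that $\rho$ agrees with an algebraic representation $\tilde\rho$ on a subgroup of finite index, which we may take normal. This subgroup is Zariski dense in $\bG$ by Borel's density theorem, so
\begin{equation}\label{conj}
\rho(\gamma)\,\tilde\rho(g)\,\rho(\gamma)^{-1}=\tilde\rho(\gamma g\gamma^{-1})\qquad(\gamma\in\G,\ g\in\bG).
\end{equation}
Hence $\chi=\tilde\rho^{-1}\rho$ is a representation with finite image commuting with $\tilde\rho$. It is therefore enough to prove Theorem~\ref{main} for $\G=\G(N)$, with $N$ large and prime to $p$. The same is clearly true of Theorem~\ref{csp}.

From now on $\G=\G(N)$ and $X=\G\backslash\HH$. Until the end of \S\ref{reps}, $n$ is odd and $m=2d$ with $d\geq3$.

\subsection{The smooth model}

Fix an isomorphism $\C\simeq\ov\Q_p$ under which the indefinite real place of $F$ induces $v$. The manifold $X$ is a component of a unitary Shimura variety whose level at $v$ is the stabilizer of a $\pi$-modular lattice. This is the case of \emph{exotic good reduction}.

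\begin{theo}[{\cite[\S5.3]{PaR}, \cite{RSZ1}, \cite[\S4]{RSZ2}}]\label{rsz}
There are a finite unramified extension $O$ of $O_{E_v}$ and a smooth projective $O$-scheme $\cX$, with geometrically connected fibres and $\cX\otimes\C=X$, having the following properties.
\begin{enumerate}
\item $\cX$ is a component of a moduli scheme of polarized abelian schemes $A$ with $O_E$-action and level structure prime to $p$. The coverings of $X$ defined by the groups $\G(N')$, $p\nmid N'$, extend to finite \'etale coverings of $\cX$, after an unramified extension of $O$.
\item $A[p^\infty]$ is the product of $A[v^\infty]$ with \'etale and multiplicative groups. The group $A[v^\infty]$ has height $2m$ and dimension $m$, and its polarization has kernel $A[\pi]$. At every point of the special fibre, $\pi$ acts on its Lie algebra with rank exactly one.
\end{enumerate}
\end{theo}

Properness holds because $V$ is definite at some real place. Let $X_0/\F_q$ be the special fibre, $k=\ov\F_p$ and $Y=X_0\otimes k$. Let $\ov\G$ be the closure of $\G$ in $\bG({\mathbb A}_f^p)$. By (1), the natural map from the profinite completion $\widehat\G$ to $\ov\G$ factors as
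\[
\widehat\G\xrightarrow{\ {\rm sp}\ }\pi_1(Y)\xrightarrow{\ \kappa\ }\ov\G .
\]
The specialization map ${\rm sp}$ is onto. For every open subgroup $\Pi\subset\pi_1(Y)$, the map ${\rm sp}^{-1}(\Pi)\to\Pi$ is an isomorphism on maximal prime-to-$p$ quotients \cite[X.3.9]{SGA1}.

\subsection{A symplectic bundle and a contact structure}

We write $\cE^{(p)}$ for the pull-back of a bundle $\cE$ by the absolute Frobenius, with its canonical connection.

\begin{prop}\label{zip}
There is a bundle $\cV$ of rank $m$ on $Y$, with an integrable connection $\nabla$, a parallel symplectic form $\la\ ,\ \ra$, line subbundles $\cL,\cC\subset\cV$ and isomorphisms
\[
\varphi_0:(\cV/\cL^\perp)^{(p)}\to\cC,\qquad\varphi_1:(\cL^\perp/\cL)^{(p)}\to\cC^\perp/\cC,
\]
such that:
\begin{enumerate}
\item $\cC$, $\varphi_0$ and $\varphi_1$ are parallel, and $\varphi_1$ respects the symplectic forms up to a nonzero constant;
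\item $\nabla$ induces an isomorphism $T_Y\to\Hom(\cL,\cV/\cL)$;
\item $\cL$ is ample.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cH$ be the $v$-part of $H^1_{\rm dR}(A/Y)$, with its Gauss--Manin connection. It is locally free of rank $m$ over ${\mathcal O}_Y[\pi]/(\pi^2)$. Let $\cF$ and $\cF^c$ be the Hodge and conjugate filtrations. Frobenius gives a parallel isomorphism ${\rm Fr}:(\cH/\cF)^{(p)}\to\cF^c$ commuting with $\pi$.

The polarization of $A[v^\infty]$ is the composition of $\pi$ with an isomorphism, which is symmetric because $\bar\pi=-\pi$. So $\cH$ has a parallel perfect symmetric pairing $(\ ,\ )$, for which $\pi$ is skew and $\cF,\cF^c$ are Lagrangian. Put $\cV=\cH/\pi\cH\simeq\pi\cH$ and $\la a,b\ra=(\pi a,b)$.

By Theorem~\ref{rsz}(2), $\pi$ has constant rank one on $\cF$, hence on its dual $\cH/\cF$, hence on $\cF^c$. The images $\cL$ and $\cC$ of $\cF$ and $\cF^c$ in $\cV$ are therefore line subbundles. Taking orthogonals,
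\[
\cF\cap\pi\cH=\pi\cL^\perp,\qquad\cF^c\cap\pi\cH=\pi\cC^\perp .
\]
On $\cH/\cF$, the coimage of $\pi$ is thus $\cV/\cL^\perp$, and $\ker\pi/{\rm im}\,\pi=\cL^\perp/\cL$. On $\cF^c$ the corresponding bundles are $\cC$ and $\cC^\perp/\cC$. So ${\rm Fr}$ induces parallel isomorphisms $\varphi_0$ and $\varphi_1$.

At a closed point with Dieudonn\'e module $\mathbb D$, the operator $\tau=\pi^{-1}{\rm Fr}$ sends the preimage of $\cL^\perp$ into $\mathbb D$ and induces $\varphi_1$. Since ${\rm Fr}$ multiplies $(\ ,\ )$ semilinearly by $\pm p$, the operator $\tau$ multiplies $\la\ ,\ \ra$ semilinearly by the unit $\pm p/\pi^2$. This proves (1).

Both bundles in (2) have rank $n$, so it suffices to prove injectivity at each point. If $\nabla_\xi$ preserves $\cL$, it preserves $\pi\cL^\perp$. The skew form $(\nabla_\xi a,b)$ on $\cF$ then has the hyperplane $\pi\cL^\perp$ in its radical, so it is zero. Hence $\nabla_\xi$ preserves $\cF$. The other factors of $A[p^\infty]$ are rigid, so $\xi=0$ by the theorems of Grothendieck--Messing and Serre--Tate.

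Finally, $\det\cF\simeq\cL\otimes\det\cL^\perp\simeq\cL^2$. The Hodge line bundle of $A$ is ample, and the other factors of $A[p^\infty]$ contribute torsion line bundles to it. This gives (3).
\end{proof}

Let $\cD=\Hom(\cL,\cL^\perp/\cL)\subset T_Y$. If $e$ is a local generator of $\cL$, then $\cD$ is the kernel of $\alpha=\la e,\nabla e\ra$. We have $d\alpha(\xi,\eta)=2\la\nabla_\xi e,\nabla_\eta e\ra$, which is nondegenerate on $\cD$. Thus $\cD$ is a contact distribution, and in particular
\begin{equation}\label{contact}
\alpha\wedge d\alpha\neq0 .
\end{equation}

\section{Hasse invariants on the special fibre}\label{strata}

\subsection{The strata}

Let $\varphi:\cL^\perp\to\cC^\perp/\cC$ be the $p$-linear map given by $\varphi_1$. Let $e$ be a local generator of $\cL$ on a $Y$-scheme $T$. The dual generator of $\cV/\cL^\perp$ is sent by $\varphi_0$ to a generator $c_1$ of $\cC$. As long as $c_1,\dots,c_i$ lie in $\cL^\perp$, let $c_{i+1}\in\cC^\perp$ be a lift of $\varphi(c_i)$.

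Modulo $c_1,\dots,c_{i-1}$, the section $c_i$ does not depend on the lifts, and it is multiplied by $u^{-p^i}$ when $e$ is multiplied by a unit $u$. By Proposition~\ref{zip}(1),
\begin{equation}\label{par}
\nabla c_i\in\cC\otimes\Omega^1_T .
\end{equation}

At a point of $Y(k)$, write $L$ and $C$ for the fibres of $\cL$ and $\cC$, and $C_i$ for the span of $c_1,\dots,c_i$ when these are defined. If $C_i\subset L^\perp$, then $C_{i+1}/C=\varphi(C_i)$, and $\varphi$ has kernel $L$. It follows that the $C_i$ are isotropic and that
\begin{equation}\label{dim}
\dim C_{i+1}=\dim C_i+1\ \text{ if }L\not\subset C_i,\qquad C_{i+1}=C_i\ \text{ if }L\subset C_i .
\end{equation}

For $0\leq j\leq d-1$, let $Z_j$ be the set of points where $C_{j+1}$ is defined and contains $L$. Put $Z_{-1}=\emptyset$. For $1\leq\sigma\leq d$, let $S_\sigma$ be the projective $Y$-scheme of isotropic subbundles $W\subset\cV$ of rank $\sigma$ which contain $\cL$ and $\cC$ and satisfy
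\begin{equation}\label{W}
\varphi_1\big((W/\cL)^{(p)}\big)=W/\cC .
\end{equation}

\begin{lemma}\label{S}
The scheme $S_\sigma$ is smooth of pure dimension $\sigma-1$. The map $S_\sigma\to Y$ is finite and identifies the tangent bundle of $S_\sigma$ with $\Hom(\cL,W/\cL)$. Its image lies in $Z_{\sigma-1}$, and it is bijective over $Z_{\sigma-1}\setminus Z_{\sigma-2}$. In particular $Z_j$ is closed, of dimension at most $j$.
\end{lemma}

\begin{proof}
Let $R'\to R$ be a small extension of Artin local $k$-algebras with kernel $I$, and let $(x,W)\in S_\sigma(R)$. The connection identifies the pull-backs of $\cV$ by the various lifts $x'$ of $x$, compatibly with the form and with $\cC$. By Proposition~\ref{zip}(2), these lifts correspond bijectively to the lifts of the line $x^*\cL$.

The Frobenius of $R'$ factors through $R$, and $\varphi_1$ is parallel. So the left side of \eqref{W} over $R'$ depends only on $(x,W)$. It determines an isotropic lift $W'$ of $W$ containing $\cC$. The lifts of $(x,W)$ are exactly the pairs $(x',W')$ with $x'^*\cL\subset W'$. They form a torsor under $\Hom(L,W/L)\otimes I$. This proves smoothness and computes the tangent bundle. It also shows that $S_\sigma\to Y$ is unramified, hence finite.

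At a point of $S_\sigma$, all the $c_i$ are defined and lie in $W$. By \eqref{dim} we get $L\subset C_\sigma$, and $W=C_\sigma$ if $L\not\subset C_{\sigma-1}$. Conversely, $C_\sigma$ defines a point of $S_\sigma$ above each point of $Z_{\sigma-1}\setminus Z_{\sigma-2}$.
\end{proof}

Next put $Y_0=Y$, and let $Y_i\subset Y_{i-1}$ be the zero scheme of
\[
a_i=\la e,c_i\ra\in H^0(Y_{i-1},\cL^{p^i-1}).
\]

\begin{lemma}\label{Yi}
For $i\leq d$, the scheme $Y_i$ is reduced of pure codimension $i$. It is normal if $i<d$. As sets, $Y_d=Z_{d-1}$.
\end{lemma}

\begin{proof}
At a point of $Y_i$ with $i\geq1$ we have $C\perp L$. So \eqref{par} gives $da_i(\xi)=\la\nabla_\xi e,c_i\ra$, and by induction the tangent space of $Y_i$ is $\{\xi\mid\nabla_\xi e\perp C_i\}$. Outside $Z_{i-2}$ we have $\dim C_i=i$, so this space has codimension $i$.

Thus $Y_i$ is locally defined by $i$ equations and is smooth of codimension $i$ outside $Z_{i-2}$. Moreover $(n-i)-\dim Z_{i-2}\geq2(d-i)+1$. So $Y_i$ is a local complete intersection which is generically smooth, and smooth in codimension one if $i<d$. The first two claims follow.

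At a point of $Y_d$, either $L\subset C_{d-1}$, or $C_d$ is a Lagrangian subspace orthogonal to $L$. In both cases $L\subset C_d$. The converse inclusion holds because $C_d$ is isotropic.
\end{proof}

Put $Z_j=Y_{n-j}$ for $d\leq j\leq n$. We obtain a chain $Y=Z_n\supset\dots\supset Z_0$.

\begin{prop}\label{chain}
For $1\leq j\leq n$ there is a finite morphism $\tilde Z_j\to Z_j$, bijective over $Z_j\setminus Z_{j-1}$, with $\tilde Z_j$ normal and projective of pure dimension $j$. The preimage of $Z_{j-1}$ is the support of a reduced Cartier divisor $D_j$, numerically equivalent to $\delta_j\,c_1(\cL)$ with $\delta_j\geq p-1$.

The components of $\tilde Z_1=S_2$ are projective lines.
\end{prop}

\begin{proof}
For $j\geq d$, take $\tilde Z_j=Y_{n-j}$ and $D_j=Y_{n-j+1}$, and apply Lemma~\ref{Yi}.

For $j<d$, put $\sigma=j+1$ and $\tilde Z_j=S_\sigma$. Write $l$ and $w$ for the first Chern classes of $\cL$ and $W$. Since $\cC\simeq\cL^{-p}$, equation \eqref{W} gives $w+pl=p(w-l)$, that is, $w=\frac{2p}{p-1}l$. The expression $e\wedge c_1\wedge\dots\wedge c_{\sigma-1}$ defines a section $b$ of a line bundle of class
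\[
w+(p+\dots+p^{\sigma-1}-1)\,l=\frac{p^\sigma+1}{p-1}\,l .
\]
By \eqref{dim}, $b$ vanishes exactly over $Z_{\sigma-2}$.

Near a point above $Z_{\sigma-2}\setminus Z_{\sigma-3}$, the sections $c_1,\dots,c_{\sigma-1}$ span a subbundle of corank one in $W$. It is parallel by \eqref{par}, and contains $L$ at the point. Tangent vectors move $e$ in every direction of $W/L$, so $db\neq0$ there. The preimage of $Z_{\sigma-3}$ has codimension at least 2. Hence $D_j={\rm div}(b)$ is reduced.

Finally, the tangent bundle of the curve $S_2$ has class $w-2l=\frac2{p-1}l$, which is positive on each component.
\end{proof}

\subsection{Connectedness}

\begin{prop}\label{conn}
In every connected finite \'etale covering $Y'\to Y$, the preimage of $Z_1$ is nonempty and connected.
\end{prop}

\begin{proof}
Write $Z_j'$ for the preimage of $Z_j$, and assume that $Z'_j$ is nonempty and connected for some $j\geq2$. Each component $T$ of $\tilde Z_j\times_YY'$ is a normal projective variety of dimension $j$. The pull-back of $D_j$ to $T$ is ample, hence nonempty and connected. The images of the various $T$ cover $Z_j'\setminus Z'_{j-1}$ and are disjoint there. So $Z'_{j-1}$ is nonempty, and any partition of it into two closed sets extends to $Z'_j$. Hence $Z'_{j-1}$ is connected.
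\end{proof}

\subsection{Symmetric differentials}

\begin{prop}\label{symm}
Let $1\leq i\leq(p-3)/2$. Every $s\in H^0(Y,\Sym^i\Omega^1_Y)$ vanishes on the contact distribution $\cD$.
\end{prop}

\begin{proof}
Let $\bar s$ be the image of $s$ in $H^0(Y,\Sym^i\cD^*)$. We show by induction that $\bar s$ vanishes at all points of $Z_j$.

At $x\in Z_0$ we have $L=C$. Then $\varphi$ is a bijective $p$-linear endomorphism of $L^\perp/L$, and its fixed vectors form an $\F_p$-structure. Each rational line $W/L$ gives a point of $S_2$ above $x$, with tangent line $\Hom(L,W/L)$. The pull-back of $s$ to $S_2$ is zero, because $S_2$ is a union of projective lines. So $\bar s(x)$ is a form of degree $i<p$ vanishing on all rational lines. Hence $\bar s(x)=0$.

For the induction step we need a slope estimate. Let $B\to Y$ be a nonconstant map from a smooth projective curve, and let $l=\deg\cL|_B>0$. For a bundle $\cE$ on $B$, let $\bar\mu(\cE)<\infty$ be the supremum of $\mu(\cE')/\deg f$, over finite maps $f:B'\to B$ and nonzero subbundles $\cE'\subset f^*\cE$. Here $\mu$ is the slope. We have $\bar\mu(\cE^{(p)})\geq p\,\bar\mu(\cE)$. Since tensor products of nef bundles are nef \cite{Ba}, we also have $\bar\mu(\Sym^i\cE)\leq i\,\bar\mu(\cE)$.

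Put $\nu=\bar\mu(\cL^\perp/\cL)$. The filtration $\cL\subset\cL^\perp\subset\cV$ gives $\bar\mu(\cV)\leq\max(l,\nu)$. A subbundle of rank $a$ of $\cC^\perp/\cC$ has a preimage of rank $a+1\leq2a$ in $\cV$, and $\deg\cC=-pl$. Using $\varphi_1$ we get
\[
p\,\nu\leq\bar\mu(\cC^\perp/\cC)\leq pl+2\max(l,\nu),\qquad\text{so}\qquad\nu\leq\frac p{p-2}\,l .
\]
As $\cD^*\simeq\cL\otimes(\cL^\perp/\cL)$, this gives
\begin{equation}\label{slope}
\bar\mu(\Sym^i\cD^*)\leq\frac{2i(p-1)}{p-2}\,l<(p-1)\,l .
\end{equation}

Now assume that $\bar s$ vanishes on $Z_{j-1}$. Since $D_j$ is reduced, the pull-back of $\bar s$ to $\tilde Z_j$ is a section of $(\Sym^i\cD^*)(-D_j)$. By \eqref{slope} and Proposition~\ref{chain}, this bundle has no nonzero section on the normalization of any curve in $\tilde Z_j$. So $\bar s$ vanishes on $Z_j$.
\end{proof}

\begin{coro}\label{closed}
Let $r\leq(p-3)/2$, and let $\omega$ be a closed $1$-form over a separable algebraic extension of the function field of $Y$. Assume that
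\[
\omega^r+s_1\omega^{r-1}+\dots+s_r=0\qquad\text{with }s_i\in H^0(Y,\Sym^i\Omega^1_Y).
\]
Then $\omega=0$.
\end{coro}

\begin{proof}
Restricting the equation to $\cD$ gives $\omega|_\cD=0$, so $\omega=f\alpha$. Then $0=\omega\wedge d\omega=f^2\,\alpha\wedge d\alpha$, and $f=0$ by \eqref{contact}.
\end{proof}

\section{The fundamental group of the special fibre}\label{fund}

\subsection{The basic locus}

The basic locus of $Y$ is the reduced closed subscheme on which $A[v^\infty]$ is isoclinic. It contains $Z_{d-1}$. Indeed, at a point of $Z_{d-1}$ the preimage of $C_d$ in the Dieudonn\'e module is a lattice stable by $\tau=\pi^{-1}{\rm Fr}$. So all the slopes of ${\rm Fr}$ are at least $1/2$, and their average is $1/2$.

Let $V'$ be the totally positive definite Hermitian space isomorphic to $V$ at all finite places except $v$. The space $V'_v$ has Witt index $d-1$. A \emph{vertex lattice} is a lattice $P\subset V'_v$ with $\pi P^\vee\subset P\subset P^\vee$. The quotient $P/\pi P^\vee$ is a nonsplit quadratic space over $\F_p$, whose dimension we denote by $2\sigma(P)$. The vertex lattices strictly contained in $P$ correspond to the nonzero totally isotropic subspaces of this quotient. The order complex of the poset of vertex lattices is the Bruhat--Tits building of $\SU(V'_v)$ \cite[\S3]{RTW}, which is contractible.

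Let $J$ be the product of the groups $\SU(\Lambda_w)\simeq\SL(m,\Z_p)$ over the places $w\neq v$ above $p$. Let $\cN$ be a connected component of the reduced basic Rapoport--Zink space at $v$. We use the following known results.

\begin{theo}\label{rz}\leavevmode
\begin{enumerate}
\item {\rm(Uniformization, \cite[Theorem 6.30]{RZ}, \cite{RSZ2}.)} Each connected component of the basic locus has the form $\G'\backslash\cN$. For a suitable identification of $V'$ with $V$ at the finite places other than $v$, the group $\G'$ consists of the elements of $\SU(V')(F)$ which lie in $\ov\G\times J$ at these places. The restriction to $\G'\backslash\cN$ of the congruence coverings is given by the projection $\G'\to\ov\G$.
\item {\rm(Bruhat--Tits stratification, \cite{Wu,HLS}, see also \cite{GH}.)} The scheme $\cN$ has a locally finite stratification indexed by the vertex lattices. The closure $\cN_P$ of the stratum $\cN_P^\circ$ is the union of the $\cN_{P'}^\circ$ for $P'\subset P$. It is smooth, projective and irreducible of dimension $\sigma(P)-1$. Up to universal homeomorphism, it is the variety of Lagrangian subspaces of $(P/\pi P^\vee)\otimes k$, in one of the two families, which meet their Frobenius image in codimension one. The stratum $\cN_P^\circ$ is a Deligne--Lusztig variety of Coxeter type, hence affine \cite{Lu}.
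\end{enumerate}
\end{theo}

\begin{lemma}\label{sc}
Every finite \'etale covering of $\cN$ is trivial.
\end{lemma}

\begin{proof}
Let $T$ be the union of the $\cN_P$ for $P$ in a downward closed set $\mathcal P$ of vertex lattices. Assume that these $\cN_P$ are simply connected, and that the order complex of $\mathcal P$ is connected and simply connected. We claim that every finite \'etale covering of $T$ is trivial. Indeed, its sets of sheets over the $\cN_P$ form a local system on the order complex, which must be constant. Each point of $T$ lies in a smallest $\cN_P$, so the sheets glue to a partition of the covering into closed subsets mapping bijectively to $T$.

It is therefore enough to show that each $\cN_P$ is simply connected. We use induction on $\sigma=\sigma(P)$. For $\sigma=1,2,3$, a family of Lagrangian subspaces is a point, $\PP^1$ or $\PP^3$. So $\cN_P$ is a point, $\PP^1$ or a surface in $\PP^3$, and is simply connected.

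Let $\sigma\geq4$. The vertex lattices strictly contained in $P$ form a spherical building of dimension $\sigma-2\geq2$, which is simply connected by the Solomon--Tits theorem. By the claim, every covering is trivial over $\cN_P\setminus\cN_P^\circ$. A connected covering of $\cN_P$ is a normal projective variety of dimension at least 2. The preimage of $\cN_P^\circ$ is affine, so its complement is connected. Hence the covering has degree one.
\end{proof}

\subsection{The congruence kernel}

\begin{prop}\label{pi1}
The kernel of $\kappa:\pi_1(Y)\to\ov\G$ is a quotient of $J$.
\end{prop}

\begin{proof}
By Proposition~\ref{conn}, $Z_1$ is connected. So it lies in one component $\G'\backslash\cN$ of the basic locus. By Lemma~\ref{sc}, a finite \'etale covering of $Y$ gives a finite $\G'$-set, namely its set of sheets over $\cN$. This defines a homomorphism $\widehat{\G'}\to\pi_1(Y)$. By Proposition~\ref{conn} again, a connected covering of $Y$ stays connected over $\G'\backslash\cN$. So this homomorphism is onto.

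Now $\G'$ is an $S$-arithmetic subgroup of $\SU(V')$, where $S$ consists of $v$ and the real places, and the $S$-rank is $d-1\geq2$. For the special unitary group of a Hermitian form in at least 4 variables over a quadratic extension, the $S$-congruence kernel is central as soon as the $S$-rank is at least 2 \cite[\S9.5]{PlR}. It is then dual to the metaplectic kernel. The latter is trivial, because $S$ contains a finite place at which the group is isotropic \cite{PrR}.

By strong approximation we get $\widehat{\G'}=\ov\G\times J$. By Theorem~\ref{rz}(1), the composition $\widehat{\G'}\to\pi_1(Y)\to\ov\G$ is the first projection. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{csp}]
A finite quotient of $\G$ of order prime to $p$ factors through $\pi_1(Y)$. The group $J$ is generated by pro-$p$ subgroups, so the quotient factors through $\ov\G$.
\end{proof}

\section{Representations of small dimension}\label{reps}

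\subsection{Strategy of the proof}

Fix $r\leq(p-3)/2$, a prime $\ell\neq p$ and an isomorphism $\C\simeq\ov\Q_\ell$. Our goal is the following precise form of Theorem~\ref{main} for odd $n$.

\begin{theo}\label{odd}
Every representation $\rho:\G\to\GL(r,\ov\Q_\ell)$ extends continuously to $\ov\G$. It agrees with an algebraic representation of $\bG$ on $\G(N')$, for some $N'$ prime to $p$.
\end{theo}

The difficulty is to show that $\rho$ factors through $\pi_1(Y)$. A priori its image need not be bounded, and it may contain elements of order $p$. We therefore work with the associated flat bundles. We show first that there are finitely many irreducible ones, then that they extend over $\cX$, and finally that they have Frobenius structures. The first two steps rest on Corollary~\ref{closed}.

Through $\C\simeq\ov\Q_p$, any bundle on $X$ with a connection or a Higgs field is defined over a finite extension $K$ of the fraction field of $O$. We enlarge $K$ freely. Let $\varpi$ be a uniformizer of $K$. Let $R$ be the local ring of $\cX_{O_K}$ at the generic point of the special fibre. It is a discrete valuation ring with uniformizer $\varpi$.

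\subsection{Finiteness}

\begin{prop}\label{finite}
For $r'\leq r$, the set $\cI_{r'}$ of isomorphism classes of irreducible flat bundles of rank $r'$ on $X$ is finite.
\end{prop}

\begin{proof}
By Simpson \cite{Si}, the affine character variety of $\G$ in rank $r'$ is homeomorphic to the moduli space of semistable Higgs bundles with vanishing Chern classes, and the Hitchin map is proper. If all Higgs fields of rank $r'$ are nilpotent, the character variety is therefore compact, hence finite.

So suppose that a Higgs field $\theta$ of rank $r'$ has a nonzero eigenvalue. Its eigenvalues $\omega_1,\dots,\omega_{r'}$ are 1-forms over a Galois extension of $K(X)$ of degree dividing $r'!$. They are holomorphic on a smooth projective model of this extension, hence closed.

The degree is prime to $p$, so the extension is tamely ramified over $R$. By Abhyankar's lemma we may enlarge $K$ to make it unramified. Fix a place above $R$. Multiplying $\theta$ by a scalar, we may assume that all the $\omega_i$ are integral there and that one of them has nonzero reduction. The coefficients of the characteristic polynomial of $\theta$ are then regular on $X_K$ and over $R$, hence on $\cX_{O_K}$. Reducing modulo $\varpi$ contradicts Corollary~\ref{closed}.
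\end{proof}

\subsection{Good reduction of flat bundles}

Call a flat bundle on $X$ \emph{$p$-integral} if, for some $K$, it is the generic fibre of an $O_K$-flat coherent sheaf with integrable connection on $\cX_{O_K}$.

\begin{prop}\label{integral}
Every flat bundle $(M,\nabla)$ of rank $r'\leq r$ on $X$ is $p$-integral.
\end{prop}

\begin{proof}
Choose \'etale coordinates $t_1,\dots,t_n\in R$, with dual derivations $\partial_i$. The operators $\nabla_i=\nabla_{\partial_i}$ commute on the $K(X)$-vector space of rational sections of $M$. For each $i$ choose a cyclic vector $x$ for $\nabla_i$, and write $\nabla_i^{r'}x=\sum_{j<r'}f_j\nabla_i^jx$. After enlarging $K$, choose $\lambda_i\in O_K$ with
\[
|\lambda_i|^{-1}=\max\Big(1,\ \max_j|f_j|^{1/(r'-j)}\Big).
\]
The $R$-lattice spanned by the $(\lambda_i\nabla_i)^jx$, $j<r'$, is stable by $\lambda_i\nabla_i$. If $\lambda_i$ is not a unit, this operator acts on the reduction of the lattice by a companion matrix which is not nilpotent. In that case its powers do not tend to zero.

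Let $\lambda$ be one of the $\lambda_i$ with smallest absolute value. The commuting operators $\lambda\nabla_i$ have bounded powers, so they preserve a common $R$-lattice $M^\circ$. The sections of $M$ which lie in $M^\circ$ form a coherent sheaf $\cM$ on $\cX_{O_K}$, stable by $\lambda\nabla$. If $\lambda$ is a unit, we are done.

Assume that $\lambda$ is not a unit. Then $\lambda\nabla$ induces a Higgs field on the torsion free sheaf $\cM/\varpi\cM$. The coefficients of its characteristic polynomial are regular in codimension one, hence everywhere. This Higgs field is not nilpotent, since otherwise the powers of every $\lambda\nabla_i$ would tend to zero. Let $\omega=\sum\omega_i\,dt_i$ be a nonzero eigenvalue. It is separable over the function field because $r'<p$. We show that $\omega$ is closed, which contradicts Corollary~\ref{closed}.

Extend scalars to the strict henselization of $R$. In any basis of $M^\circ$, the matrices $A_i$ of the $\lambda\nabla_i$ satisfy
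\begin{equation}\label{flat}
\lambda(\partial_iA_j-\partial_jA_i)+[A_i,A_j]=0 .
\end{equation}
Modulo $\lambda$, the operators $\lambda\nabla_i$ are linear and commute. By Hensel's lemma, the decomposition of $M^\circ/\varpi M^\circ$ into the generalized eigenspace of $\omega$ and the sum of the others lifts to a decomposition of $M^\circ/\lambda M^\circ$ stable by all these operators. In a basis lifting it, the off-diagonal blocks of the $A_i$ are divisible by $\lambda$.

Let $B_i$ be the diagonal block of $A_i$ belonging to $\omega$, and let $a$ be its size. Taking the trace of this block of \eqref{flat} gives
\[
\lambda(\partial_i\tr B_j-\partial_j\tr B_i)\equiv0\pmod{\lambda^2}.
\]
Since $\tr B_i\equiv a\,\omega_i\pmod\varpi$ and $0<a<p$, we get $d\omega=0$.
\end{proof}

\subsection{Frobenius structures}

The $q$-power Frobenius of $X_0$ lifts locally to $O$-morphisms $\phi$ of the formal completion of $\cX$, and two lifts agree modulo $\pi$. Since $p\geq5$, we have $|\pi|=|p|^{1/2}<|p|^{1/(p-1)}$. So the elements $\pi^a/a!$ lie in $O$ and tend to zero. If $\cM$ is a coherent sheaf with integrable connection on $\cX_{O_K}$, Taylor's formula therefore glues the local pull-backs $\phi^*\cM$. The result is algebraic by Grothendieck's existence theorem.

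This defines a functor $\Phi^*$ from $p$-integral flat bundles to $p$-integral flat bundles. It preserves ranks and commutes with internal Hom.

\begin{lemma}\label{ff}
The functor $\Phi^*$ is fully faithful. It permutes $\cI_{r'}$ for every $r'\leq r$.
\end{lemma}

\begin{proof}
For the first claim it suffices to show that, locally, $\cM$ and $\phi^*\cM$ have the same parallel sections. Choose invertible \'etale coordinates $t_i$, and the lift with $\phi^*t_i=t_i^q$. Then
\[
\phi^*\cM=\bigoplus_{0\leq a_1,\dots,a_n<q}t^a\otimes\cM,
\]
and $t_i\partial_i$ acts on the summand of index $a$ by $a_i+q\nabla_{t_i\partial_i}$. This operator is injective if $0<a_i<q$, because $q/a_i$ is divisible by $p$ in $\Z_p$. So the parallel sections are exactly those of the summand $a=0$ which are parallel in $\cM$.

For the second claim we use induction on $r'$, together with Propositions~\ref{finite} and~\ref{integral}. Let $M\in\cI_{r'}$. If $\Phi^*M$ were reducible, it would contain an irreducible flat subbundle of smaller rank. By induction this subbundle is of the form $\Phi^*M'$. Then $\Hom(M',M)\neq0$, which is absurd. So $\Phi^*$ maps the finite set $\cI_{r'}$ injectively to itself.
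\end{proof}

We now use the theory of companions \cite{Ab,AE,Ke1}, in the following form. Consider an irreducible convergent $F$-isocrystal on $X_0$, with coefficients in $\ov\Q_p$ and determinant of finite order. It has a \emph{companion}, that is, an irreducible lisse $\ov\Q_\ell$-sheaf with the same characteristic polynomials of Frobenius at all closed points, via $\ov\Q_p\simeq\ov\Q_\ell$. Moreover these polynomials determine the isocrystal.

\begin{prop}\label{count}
Every irreducible representation of $\G$ over $\ov\Q_\ell$ of dimension $r'\leq r$ comes from a continuous representation of $\pi_1(Y)$.
\end{prop}

\begin{proof}
By Lemma~\ref{ff}, after replacing $q$ by a power we have $\Phi^*M\simeq M$ for all $M\in\cI_{r'}$. A connection with a Frobenius structure is convergent, by Dwork's argument (see \cite[\S2]{Ke2}). So each $M$ defines a convergent $F$-isocrystal on $X_0$. It is irreducible over every finite extension of $\F_q$, because the underlying connection is. The group $\cI_1$ is finite, so a power of $\det M$ is the trivial connection, on which any Frobenius structure is a constant. After rescaling, the determinant thus has finite order.

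The companion of $M$ is irreducible over every finite extension of $\F_q$, so its restriction to $Y$ is irreducible. Suppose that the companions of $M$ and $M'$ are isomorphic on $Y$. They then differ by a character of ${\rm Gal}(k/\F_q)$, which has finite order since their determinants do. So they become isomorphic over a finite extension of $\F_q$. The same is then true of the isocrystals, and $M\simeq M'$.

We have found $|\cI_{r'}|$ distinct irreducible representations of $\pi_1(Y)$ of dimension $r'$. The image of $\G$ in $\pi_1(Y)$ is dense, so they give distinct irreducible representations of $\G$. By the Riemann--Hilbert correspondence, $\G$ has exactly $|\cI_{r'}|$ irreducible representations of dimension $r'$. So all of them are obtained.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{odd}]
Write $\rho$ in block triangular form with irreducible diagonal blocks. By Proposition~\ref{count}, these blocks come from $\pi_1(Y)$. Since $\G$ is finitely generated, we may conjugate $\rho$ so that it takes values in the integers of a finite extension of $\Q_\ell$. It then extends to $\widehat\G$. Let $\Pi\subset\pi_1(Y)$ be the open subgroup on which the diagonal blocks are trivial modulo the maximal ideal. The group $\rho({\rm sp}^{-1}\Pi)$ is pro-$\ell$, so $\rho$ factors through $\pi_1(Y)$.

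By Proposition~\ref{pi1}, $\rho|_{\ker\kappa}$ gives a representation of $J$. Its image is finite, since $J$ is virtually pro-$p$. Each root subgroup $\Z_p\subset\SL(m,\Z_p)$ is normalized by the diagonal torus, whose orbits on its nontrivial characters have at least $p-1$ elements. As $r<p-1$, the root subgroups act trivially. They generate $J$, so $\rho$ factors through $\ov\G$.

Choose an open subgroup $\prod_{\ell'\neq p}U_{\ell'}$ of $\ov\G$ with pro-$\ell$ image, such that each $U_{\ell'}$ is generated by pro-$\ell'$ subgroups. Then $\rho$ is trivial on $U_{\ell'}$ for $\ell'\neq\ell$. On $U_\ell$ it is analytic. Its differential integrates to an algebraic representation, because $\bG$ is semisimple and simply connected. The two agree on an open subgroup.
\end{proof}

\begin{rema}
The hypothesis $n\geq5$ enters through Proposition~\ref{pi1}, where the building must have dimension at least 2. The bound on $r$ comes from \eqref{slope} and is probably not optimal.
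\end{rema}

\section{Lattices in $\SU(n,1)$ with $n$ even}\label{even}

Now let $n\geq6$ be even, and let $\rho:\G\to\GL(r,\C)$ with $2r+3\leq p$. Call a vector $u\in V$ \emph{good} if $h(u,u)$ is totally positive and if, at every place $w$ above $p$, we have $u\in\Lambda_w$ and $h(u,u)\in\Z_p^\times$. The set of good vectors is $\G$-invariant. By weak approximation it is dense in the positive cone of $\C^{n,1}$.

A good vector splits off from $\Lambda_w$ for every $w$ above $p$. On $\Lambda_v\cap u^\perp$ the form $h$ is divisible by $\pi$, and its determinant is $\pi^{m-1}$ times a unit. So this lattice is $\pi$-modular, hence a sum of planes as in the introduction \cite{Ja}. Put $\bG_u={\rm Res}_{F/\Q}\SU(u^\perp)$. Then $\G_u=\G\cap\bG_u(\Q)$ is a $p$-special lattice in $\SU(n-1,1)$. By Theorem~\ref{odd}, $\rho$ agrees on a subgroup of finite index of $\G_u$ with an algebraic representation $\rho_u$ of $\bG_u$.

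\subsection{Gluing the algebraic parts}

\begin{lemma}\label{glue}
There is a unique algebraic representation $\tilde\rho$ of $\bG$ which restricts to $\rho_u$ for every good vector $u$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_5$ be good vectors spanning a positive definite space of dimension 5. For $i\neq j$, the group $\bG_{u_i}\cap\bG_{u_j}$ is $\Q$-simple with noncompact real points. By Borel density, $\rho_{u_i}$ and $\rho_{u_j}$ agree on it.

Let $u_6,\dots,u_m$ be an orthogonal basis of the orthogonal complement of $u_1,\dots,u_5$. Represent $T\in{\mathfrak u}(V)$ by the skew-Hermitian matrix $h(Tu_a,u_b)$. For $a\leq b$, let ${\mathfrak u}_{ab}$ be the space of those $T$ whose matrix is supported at $(a,b)$ and $(b,a)$. Fix a nonzero $T_0\in{\mathfrak u}_{mm}$, and note that $\tr T_0\neq0$. For $(a,b)\neq(m,m)$, put
\[
\g_{ab}=\{T-(\tr T/\tr T_0)\,T_0\mid T\in{\mathfrak u}_{ab}\}.
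\]
The Lie algebra $\g$ of $\bG$ is the direct sum of the $\g_{ab}$. For $i\leq5$, the Lie algebra of $\bG_{u_i}$ is the sum of those with $i\notin\{a,b\}$.

Define $\psi$ on $\g_{ab}$ to be $d\rho_{u_i}$, for any $i\leq5$ outside $\{a,b\}$. This does not depend on $i$. Any two summands lie in the Lie algebra of a common $\bG_{u_i}$, so $\psi$ is a Lie algebra homomorphism. Moreover $\psi$ is determined by any three of the $\rho_{u_i}$. So it does not change when one of the five vectors is changed.

The 5-tuples spanning a positive definite 5-dimensional subspace of $\C^{n,1}$ form a connected open set, in which good tuples are dense. In a product neighbourhood of any point of this set, two good tuples are joined by changing one vector at a time. Hence $\psi$ is the same for all good tuples. Every good vector belongs to a good tuple, and we take for $\tilde\rho$ the representation with differential $\psi$.
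\end{proof}

By uniqueness, \eqref{conj} holds. So $\chi=\tilde\rho^{-1}\rho$ is a representation of $\G$ which commutes with $\tilde\rho$ and has finite image on every $\G_u$.

\subsection{The remaining factor}

The following lemma completes the proof of Theorem~\ref{main}.

\begin{lemma}
The representation $\chi$ has finite image.
\end{lemma}

\begin{proof}
Let $B_u\subset\HH$ be the complex hyperplane defined by a good vector $u$. The tangent spaces of the $B_u$ are dense among all complex tangent hyperplanes of $\HH$.

Let $\chi_1$ be an irreducible constituent of $\chi$, or a conjugate of one by an automorphism of $\C$. Its equivariant harmonic map \cite{C1} is pluriharmonic, so its restriction to $B_u$ is harmonic. Since $\chi_1(\G_u)$ is finite and $\G_u\backslash B_u$ is compact, this restriction is constant. By density the map is constant, so $\chi_1$ is unitary.

Let $\chi_1,\chi_2$ be two constituents, and put ${\mathbb U}=\Hom(\chi_1,\chi_2)$. By Theorem~\ref{odd}, both are trivial on a $p$-special subgroup of $\G_u$. By Theorem~\ref{odd} in dimension one, that subgroup has first Betti number zero. Hence $H^1(\G_u,{\mathbb U})=0$. A class in $H^1(\G,{\mathbb U})$ is represented by the sum of a holomorphic and an antiholomorphic form. The restriction of this sum to $\G_u\backslash B_u$ is harmonic and exact, hence zero. By density, $H^1(\G,{\mathbb U})=0$.

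It follows that $\chi$ is semisimple and that its constituents are cohomologically rigid. Taking $\chi_1=\chi_2$ also gives $b_1(\G)=0$, so their determinants have finite order. By \cite[Theorem 1.1]{EG1}, an irreducible cohomologically rigid local system with finite determinant on a smooth projective variety is defined over the ring of integers of a number field. All the Galois conjugates of the constituents are unitary, so their images are finite.
\end{proof}

\subsection{Proof of Corollary~\ref{geom}}

Here $n\geq5$ is arbitrary. By Zariski density, $\tilde\rho$ maps the connected group $\bG(\R)$ into $G$. Let $\rho_0$ be its restriction to the factor $\SU(n,1)$. Let $\rho_{\rm cpt}$ be the product of $\chi$ with its restriction to the compact factor. This proves (1).

The fixed point set of $\rho_{\rm cpt}(\G)$ in the symmetric space of $G$ is nonempty, totally geodesic and invariant under $\rho_0$. By the Karpelevich--Mostow theorem it contains a totally geodesic orbit of $\rho_0$. This gives a totally geodesic map which is equivariant under both $\rho$ and $\rho_0$. Any other equivariant harmonic map is parallel to it \cite{Ha}, hence totally geodesic. This proves (2).

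Computing the Toledo invariant with this map gives the first claim of (3). Finally, a nonconstant totally geodesic map $\HH\to{\mathbb H}^{n'}_\C$ is a holomorphic or antiholomorphic isometric embedding, which gives the second claim. \qed

\end{document}
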